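\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Normality of the sums of regular series]{Normality of the sums of regular series and the ``randomness'' of the powers of the Thue--Morse constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

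\begin{document}

\begin{abstract}
We prove that the square of the Thue--Morse constant is normal in base 2, and that so is every polynomial in this constant with rational coefficients and degree at least 2. This follows from a general dichotomy. If $f$ is an integer-valued regular sequence whose matrices satisfy suitable irreducibility and expansion conditions, then for every integer $b\ge2$ the number $\sum f(n)b^{-n}$ is either rational or normal in base $b$. For unimodular matrices, such as those of Stern's diatomic sequence, we obtain a power saving in the discrepancy. The digits then obey the large deviations principle that Barral and Loiseau conjectured for Pi, provided the number of blocks exceeds a fixed exponential of their length.
\end{abstract}

\maketitle

\section{Introduction}

Given an integer $b\ge2$, a real number $\alpha$ is \emph{normal in base $b$} if every word of length $n$ occurs in its expansion with frequency $b^{-n}$. Equivalently, $(b^j\alpha)_{j\ge0}$ is equidistributed modulo 1. Almost every number is normal, but the classical explicit examples were built for the purpose: concatenations such as Champernowne's, or series whose partial sums have very long periods, such as those of Stoneham and Korobov (see \cite{Bu}).

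For constants that arise on their own, one mostly has conjectures. Bailey and Crandall \cite{BC} proposed a hypothesis implying that $\sum r(n)b^{-n}$ is rational or normal in base $b$ whenever $r\in\Q(X)$ vanishes at infinity. This would settle the cases of Pi and $\log2$ in base 2. Barral and Loiseau \cite{BaL} conjectured more: in the expansions of Pi and of Euler's constant, the averages over blocks of digits should satisfy the same large deviations principle (LDP) as for a sequence of independent uniform digits.

\medskip

In this paper, we prove the alternative ``rational or normal'' unconditionally for a class of series coming from Mahler's method, whose coefficients are regular sequences in the sense of Allouche and Shallit \cite{AS}. Two of the best known constants of that theory are concerned. Let $t_n\in\{0,1\}$ be the parity of the sum of the binary digits of $n$. Let $s$ be Stern's sequence, defined by $s(0)=0$, $s(1)=1$, $s(2n)=s(n)$ and $s(2n+1)=s(n)+s(n+1)$. Set
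$$
\tau_b=\sum_{n\ge0}\frac{t_n}{b^{n+1}},\qquad \sigma_b=\sum_{n\ge0}\frac{s(n)}{b^n}.
$$
Both numbers are transcendental \cite{Mah,Co}, and $\tau_2=0.412454\ldots$ is the Thue--Morse constant. The following is a special case of the results of Section~\ref{State}.

\begin{thm}\label{th1} Let $b\ge2$ be an integer.
\begin{enumerate}
\item For every $R\in\Q[X]$ of degree at least $2$, the number $R(\tau_b)$ is normal in base $b$.
\item The number $\sigma_b$ is normal in base $b$. Moreover, the discrepancy of $(b^j\sigma_b)_{j<N}$ modulo $1$ is $O(N^{-c})$ for some $c>0$.
\end{enumerate}
\end{thm}

\begin{rem}
(1) The expansion of $\tau_b$ contains only $O(n)$ words of length $n$, so the condition on the degree is necessary.

(2) By Weyl's criterion, part (1) shows that $(b^j\tau_b^2,\dots,b^j\tau_b^M)_{j\ge0}$ is equidistributed modulo $\Z^{M-1}$ for every $M\ge2$. Thus the digits of the successive powers are also independent of one another.

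(3) We prove nothing about Pi or Euler's constant, nor about the above numbers in bases multiplicatively independent of $b$.
\end{rem}

We know of no earlier proof of normality for the sum of an integer-valued regular series. On the Diophantine side, Bell, Bugeaud and Coons \cite{BBC} proved that these sums are rational or transcendental, and are never Liouville numbers. On the side of digits, Drmota, Mauduit and Rivat \cite{DMR} proved that the subsequence $(t_{n^2})$ is normal. Bergelson and Downarowicz \cite{BD} constructed numbers of zero entropy whose squares do not have zero entropy. Manai \cite{Man} proved that nonlinear polynomials of suitable \emph{random} numbers are almost surely normal.

Our starting point is that, for most $j$, the point $b^j\alpha$ is very close to a coordinate of a random walk on a torus. The steps are the matrices of the regular sequence, and the randomness comes from the leading digits of $j$. (Random walks on tori were used in a different way in \cite{DGW}, for typical points of self-similar sets.) When the matrices are unimodular and strongly irreducible, we can apply the theorem of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, once we have a Diophantine bound for the starting points.

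That theorem and its extensions in \cite{HdS} concern automorphisms, and they do not cover $\tau_b$: already for the square the determinant is $-2$. Instead, we exploit the invariance of the limit measures under multiplication by $b$. We first show that all their ergodic components have positive entropy, and then that positive entropy forces equidistribution.

Several ideas in the proof are borrowed. Repulsion from rational points plays the role it has in \cite{BFLM,BQ1}, and conditioning on the trajectory of the walk comes from Benoist and Quint \cite{BQ1}. The passage from entropy to equidistribution goes back to Host \cite{Ho}, and the use of convolution powers for this purpose to Lindenstrauss, Meiri and Peres \cite{LMP}. Proposition~\ref{flat} is related to the local entropy averages of Hochman and Shmerkin \cite{HS} and to Khalil's flattening theorem \cite{Kh}.

\medskip

The general results are stated in Section~\ref{State} and applied to $\tau_b$ and $\sigma_b$ in Section~\ref{examples}. Section~\ref{LD} deals with large deviations. The proofs of the general results occupy Sections~\ref{Proofs} and~\ref{Proofs2}. We first collect the known facts that we use.

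Throughout, $\T^d=\R^d/\Z^d$ and $e(t)=\exp(2\pi it)$. We write $|\cdot|$ for Euclidean and operator norms, and $\|x\|$ for the distance from $x$ to $\Z^d$. Points are columns and frequencies are rows, so that $\widehat\nu(\zeta)=\int e(\zeta x)\,{\rm d}\nu(x)$.

\subsection*{General facts about products of random matrices}

Let $d\ge2$. A subsemigroup of $GL_d(\R)$ is \emph{strongly irreducible} if it preserves no finite union of nonzero proper subspaces. It is \emph{proximal} if some matrix of rank one is a limit of scalar multiples of its elements. For a strongly irreducible semigroup, this amounts to containing a matrix with a simple dominant eigenvalue. By a theorem of Goldsheid and Margulis \cite{GM}, a strongly irreducible semigroup is proximal as soon as its Zariski closure, which is a group, is proximal (see also \cite{BQ2}).

\begin{thm}\label{RM}
Let $G_1,G_2,\dots$ be i.i.d. matrices whose law has finite support, generating a strongly irreducible and proximal semigroup. Set $g_n=G_1\cdots G_n$.
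\begin{enumerate}
\item {\rm(\cite[Ch.~III]{BoL})} There is a random line $Z$ such that $g_n(\R y)\to Z$ in probability for every $y\ne0$, and $\P(Z\subset U)=0$ for every proper subspace $U$.
\item {\rm(\cite[Ch.~III]{BoL})} Uniformly in unit vectors $y$, $n^{-1}\E\log|g_ny|$ converges to a number $\lambda_1>d^{-1}\E\log|\det G_1|$.
\item {\rm(\cite[Theorem~A]{BFLM})} If $G_1\in SL_d(\Z)$, there are $\lambda,K>0$ with the following property. Let $x\in\T^d$, $a\in\Z^d\setminus\{0\}$ and $0<t<1/2$. If $|\E e(ag_nx)|>2t$ and $n>K\log(2|a|/t)$, then $\|qx\|\le qe^{-\lambda n}$ for some positive integer $q\le(2|a|/t)^K$.
\end{enumerate}
\end{thm}

\subsection*{General facts about normality and Fourier transforms}

If $\alpha$ is normal in base $b$, then so is $r\alpha+r'$ for all rationals $r\neq0$ and $r'$ (Wall \cite{Wa}). So is $\alpha+\beta$ if the expansion of $\beta$ contains $e^{o(n)}$ words of length $n$ (Rauzy \cite{Ra}).

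For a measure $\lambda$ on $\R^p$, let $\mathsf m(\lambda,\delta)$ be the supremum of the masses of the balls of radius $\delta$. Let $\lambda$ and $w$ have total mass at most 1. Esseen's inequality \cite[Lemma~7.17]{TV} reads
\begin{equation}\label{esseen}
\mathsf m(\lambda,\delta)\le C_p\,\delta^p\int_{|\zeta|\le1/\delta}|\widehat\lambda(\zeta)|\,{\rm d}\zeta .
\end{equation}
If $\lambda$ and $w$ are carried by the balls of center 0 and radii $\rho_1\ge1$ and $\rho_2\ge1$, the double large sieve inequality \cite[Lemma~2.4]{BI} gives
\begin{equation}\label{sieve}
\Big|\int\widehat\lambda\,{\rm d}w\Big|^2\le C_p\,(\rho_1\rho_2)^p\,\mathsf m(\lambda,1/\rho_2)\,\mathsf m(w,1/\rho_1).
\end{equation}
(It is stated there for finite sums, and extends to measures by approximation.)

\section{Normality of the sums of regular series}\label{State}

Fix integers $b,k\ge2$. Let $A_0,\dots,A_{k-1}$ be integer matrices of order $d$ with nonzero determinants. Let $u\in\Z^d$ be a row with $uA_0=u$, and let $v\in\Z^d$ be a column. If $m<k^n$ has digits $m_0,\dots,m_{n-1}$ in base $k$, starting from the least significant one, we set
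$$
M_n(m)=A_{m_{n-1}}\cdots A_{m_0},\qquad f(m)=uM_n(m)v .
$$
The value $f(m)$ does not depend on $n$. Integer-valued $k$-regular sequences are the sequences of this form, singular matrices being allowed in general. Since $f$ grows at most polynomially, we can define
$$
\alpha=\sum_{m\ge0}f(m)b^{-m}.
$$

Let $G_1,G_2,\dots$ be independent copies of $A_i$, with $i$ uniform in $\{0,\dots,k-1\}$, and let $g_n=G_1\cdots G_n$. Thus $g_n$ has the law of $M_n(m)$ for $m$ uniform in $[0,k^n)$. We use three assumptions, in which $C_0,c_0>0$ are constants and $n\ge1$ is arbitrary.

\medskip
{\bf (1) Escape from hyperplanes.}

{\bf (A1)} $\P(ug_ny=t)\le C_0e^{-c_0n}$ for all $y\in\R^d\setminus\{0\}$ and $t\in\R$.

\medskip
{\bf (2) Expansion.}

{\bf (A2)} $\P(|g_ny|\le e^{c_0n}|y|)\le C_0e^{-c_0n}$ for all $y\in\R^d\setminus\{0\}$.

\medskip
{\bf (3) Persistence of denominators.}

{\bf (A3)} $\P(g_nz=0)\le C_0q^{-c_0}$ for every $z\in\T^d$ of finite order $q$.

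\begin{thm}\label{main}
Assume {\bf (A1-3)}. Then $\alpha$ is either rational or normal in base $b$.
\end{thm}

The next result reduces these assumptions to algebraic conditions.

\begin{defi}
A family of nonsingular integer matrices of order at least 2 is \emph{admissible} if the semigroup it generates is strongly irreducible and proximal, and if each element of this semigroup has coprime entries.
\end{defi}

\begin{thm}\label{criterion}
Suppose that the $A_i$ are block diagonal, with blocks of pairwise distinct orders. Suppose that the family of matrices in each block is admissible, and that $u$ has a nonzero component in each block. Then {\bf (A1-3)} hold.
\end{thm}

In the unimodular case the entries are automatically coprime, and we also obtain a rate.

\begin{thm}\label{speed}
Suppose that $d\ge2$, that the $A_i$ generate a strongly irreducible and proximal subsemigroup of $SL_d(\Z)$, and that $\alpha$ is irrational. There are $C,c>0$ such that, for all $N\ge1$, all $\theta\in\R$ and all integers $h$ with $1\le|h|\le N^c$,
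$$
\Big|\sum_{0\le j<N}e(hb^j\alpha+j\theta)\Big|\le CN^{1-c}.
$$
\end{thm}

\begin{rem}
The rational alternative does occur. The sequence $f(n)=b\,s(n)-s(n+1)$ has the same matrices as Stern's sequence, and its sum is $0$.
\end{rem}

\section{Examples}\label{examples}

\subsection{Polynomials in the Thue--Morse constant}

Let
$$
F(z)=\prod_{i\ge0}(1-z^{2^i})=\sum_{n\ge0}(1-2t_n)z^n .
$$
Fix $m\ge2$ and set $P(z)=(1-z)^m$, so that $F^m(z)=P(z)F^m(z^2)$. For a power series $H$, define $\Lambda_0H$ and $\Lambda_1H$ by $H(z)=(\Lambda_0H)(z^2)+z(\Lambda_1H)(z^2)$. On the space of polynomials $q$ of degree less than $m$, with its monomial basis, the maps
$$
A_iq=\Lambda_i(Pq)\qquad(i=0,1)
$$
have integer matrices, and $\Lambda_i(qF^m)=(A_iq)F^m$. Hence the coefficients of $F^m$ have the form described in Section~\ref{State}, with $k=2$, $d=m$, $v=1$ and $u(q)=q(0)$. Clearly $uA_0=u$.

\begin{prop}\label{TM}
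For every $m\ge2$, the pair $(A_0,A_1)$ is admissible.
\end{prop}

\begin{proof}
If $A_iq=0$, then $Pq$ is even or odd, so $(1-z)^mq(z)=\pm(1+z)^mq(-z)$. Thus $(1+z)^m$ divides $q$, and $q=0$. This shows that the $A_i$ are invertible over $\Q$, and also modulo every odd prime. Modulo 2, the polynomial $q_0=(1+z)^{m-1}$ satisfies $Pq_0=(1+z)q_0(z^2)$, so it is fixed by both matrices. Hence no product vanishes modulo a prime.

Given $q$, let $\widetilde q=zq-\gamma P(-z)$ be the remainder of $zq$ modulo $P(-z)=(1+z)^m$. Since $P(z)P(-z)$ is even,
$$
A_1\widetilde q=\Lambda_1(zPq)=A_0q .
$$
So $U=A_1^{-1}A_0$ is multiplication by $z$ on $\R[z]/((1+z)^m)$, and $-U$ is unipotent with a single Jordan block. The same is true of $U^{2n}$ for all $n\ge1$. The invariant subspaces of $U^{2n}$ are therefore the ideals generated by the $(1+z)^j$, and there is exactly one in each dimension.

Suppose that the semigroup preserves a finite union of nonzero proper subspaces. Those of maximal dimension are permuted by $A_0$ and $A_1$, so each is invariant under some $U^{2n}$. There is thus only one of them, generated by $q=(1+z)^j$ with $1\le j<m$, and it is invariant under $A_0$ and $A_1$. Then $1+z^2$ divides
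$$
(A_0q)(z^2)+z(A_1q)(z^2)=(1-z)^m(1+z)^j,
$$
which is absurd. So the semigroup is strongly irreducible.

Finally, its Zariski closure contains $U$, and $n^{1-m}U^{2n}$ converges to a matrix of rank one. By the theorem of Goldsheid and Margulis, the semigroup is proximal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}(1)]
The number $\beta=F(1/b)=b/(b-1)-2b\tau_b$ is transcendental. If $R$ has degree $M\ge2$, we can write
$$
R(\tau_b)=\gamma_0+\gamma_1\tau_b+\gamma_2\alpha,\qquad \alpha=\sum_{m=2}^Ma_m\beta^m,
$$
with rational $\gamma_i$, integer $a_m$, and $\gamma_2a_M\neq0$. The irrational number $\alpha$ is the sum of the series obtained from the direct sum of the above representations for $2\le m\le M$, with $v=(a_m\cdot1)_m$. By Proposition~\ref{TM} and Theorems~\ref{criterion} and~\ref{main}, it is normal in base $b$. The theorems of Wall and Rauzy then show that $R(\tau_b)$ is normal.
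\end{proof}

\subsection{Stern's diatomic sequence}

The row $(s(n),s(n+1))$ equals $u=(0,1)$ for $n=0$. When $n$ is replaced by $2n+i$, it is multiplied on the right by $A_i$, where
$$
A_0=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad A_1=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
$$
A line with finite orbit would be fixed by a power of $A_0$ and by a power of $A_1$, which is impossible. Also, $A_0A_1$ has trace 3. So the semigroup is strongly irreducible and proximal. As $\sigma_b$ is irrational, Theorem~\ref{speed} and the Erd\H os--Tur\'an inequality yield Theorem~\ref{th1}(2).

\section{Large deviations for the digits, and a conjecture}\label{LD}

Let $\Phi$ be a continuous map from $\{0,\dots,b-1\}^{\mathbb N}$ to $\R^p$, and let $S_n\Phi$ be its Birkhoff sums under the shift $T$. The laws $\mu_n$ of $S_n\Phi/n$ under the uniform Bernoulli measure satisfy the LDP with the good rate function
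$$
I(x)=\inf\{\log b-h_\nu(T):\ \nu\text{ is $T$-invariant and }\nu(\Phi)=x\}
$$
(see \cite[Section~3.2]{BaL}). Given positive integers $K(n)$ and the digit sequence $\mathbf a$ of the fractional part of $\alpha$, set
$$
\mu_n^\alpha=\frac1{K(n)}\sum_{0\le j<K(n)}\delta_{S_n\Phi(T^{jn}\mathbf a)/n}.
$$
Property $(\mathcal P)$ of \cite{BaL} asks that $(\mu_n^\alpha)$ satisfy the LDP with rate $I$ whenever $\liminf n^{-1}\log K(n)$ exceeds the supremum of the finite values of $I$. This supremum is at most $\log b$. We obtain the property with a larger threshold.

\begin{thm}\label{ldp}
Under the assumptions of Theorem~\ref{speed}, and in particular for $\alpha=\sigma_b$, there is $\kappa_0<\infty$ with the following property. If $\liminf n^{-1}\log K(n)>\kappa_0$, then for every continuous $\Phi$ the sequence $(\mu^\alpha_n)$ satisfies the LDP with rate function $I$.
\end{thm}

\begin{proof}
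Write $K=K(n)$. Averaging Theorem~\ref{speed}, with $N=nK$, over $\theta=0,\frac1n,\dots,\frac{n-1}n$ gives
$$
\Big|\sum_{j<K}e(hb^{jn}\alpha)\Big|\le CnK^{1-c}\qquad(1\le|h|\le K^c).
$$
By the Erd\H os--Tur\'an inequality, $(b^{jn}\alpha)_{j<K}$ has discrepancy $O(nK^{-c}\log K)$. This is $o(b^{-n})$ if $\kappa_0=2c^{-1}\log b$. So, uniformly, each word of length $n$ has frequency $(1+o(1))b^{-n}$ among the first $K$ blocks.

By uniform continuity, $S_n\Phi/n$ varies by $o(1)$ on each cylinder of length $n$. Hence, for every $\delta>0$ and all large $n$, every Borel set $E$ and its $\delta$-neighborhood $E_\delta$ satisfy $\mu_n^\alpha(E)\le2\mu_n(E_\delta)$ and $\mu_n(E)\le2\mu_n^\alpha(E_\delta)$. Since $I$ is a good rate function, the LDP passes from $(\mu_n)$ to $(\mu_n^\alpha)$.
\end{proof}

We do not reach the threshold $\log b$, and our proof of Theorem~\ref{main} gives no rate. The following therefore remains open.

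\begin{con}
For every $b\ge2$, the digits of $\tau_b^2$ and of $\sigma_b$ in base $b$ satisfy $(\mathcal P)$.
\end{con}

\section{Proof of the main result}\label{Proofs}

We assume that $\alpha$ is irrational. Fix $B\ge2$ bounding the norms of the $A_i$ and of their inverses. Unless otherwise stated, the positive constants $C$ and $c$ depend only on $b$, $u$, $v$ and the matrices, and may change from line to line.

\subsection{The digits as a random walk}

For $\ell\ge0$, set
$$
Y_\ell=\sum_{0\le r<k^\ell}b^{-r}M_\ell(r)v\in\Q^d,\qquad \nu_\ell=k^{-\ell}\sum_{0\le r<k^\ell}\delta_{b^rY_\ell},
$$
where $\nu_\ell$ is viewed as a measure on $\T^d$. We have $|Y_\ell|\le CB^\ell$ and $b^{k^\ell}Y_\ell\in\Z^d$. Moreover,
$$
Y_{n+\ell}=\sum_{m'<k^n}b^{-k^\ell m'}M_n(m')Y_\ell .
$$
Multiply this by $b^{k^\ell m+r}$, where $0\le m<k^n$ and $0\le r<k^\ell$. The terms with $m'<m$ become integer vectors, and those with $m'>m$ are bounded by a geometric series. This gives
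\begin{equation}\label{walk}
\big\|b^{k^\ell m+r}Y_{n+\ell}-M_n(m)\,b^rY_\ell\big\|\le CB^{n+\ell}b^{r-k^\ell}.
\end{equation}
Since $|f(m)|\le C(1+m)^{\log_kB}$, we also have
\begin{equation}\label{tail}
|\alpha-uY_\ell|\le CB^\ell b^{-k^\ell}.
\end{equation}

The next lemma keeps the starting points $b^rY_\ell$ away from rational points with small denominators. It does not use {\bf (A1-3)}.

\begin{lem}\label{dioph}
There is $C_1>0$ such that, for all integers $\ell,q\ge1$ and $0\le r\le k^\ell-C_1(\ell+\log q)$,
$$
\|qb^rY_\ell\|\ge b^{-C_1(\ell+\log q)}.
$$
\end{lem}

\begin{proof}
By \cite[Theorem~1.1]{BBC}, the value at $1/b$ of the generating series of a regular sequence is not a Liouville number. So there is $\mu>0$ such that $\|q'\alpha\|\ge(2q')^{-\mu}$ for all $q'\ge1$.

Let $H=\ell+\log q$, let $\Lambda>1$ be a large constant, and set $C_1=2k\Lambda$. Let $i$ be the least integer with $k^i\ge\Lambda H$. Then $2k^i\le C_1H\le k^\ell-r$. Hence $i<\ell$, and $m=\lceil r/k^i\rceil$ is less than $k^{\ell-i}$.

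Suppose that $\|qb^rY_\ell\|\le b^{-2k^i}$. Then $\|qb^{k^im}Y_\ell\|\le b^{-k^i}$. With $M=M_{\ell-i}(m)$, \eqref{walk} gives
$$
\|qMY_i\|\le CqB^\ell b^{-k^i}.
$$
Multiply by the integer row $u\adj M$, whose norm is at most $CB^{d\ell}$, and use \eqref{tail}. For $q'=q|\det M|$ we obtain
$$
1\le q'\le e^{C_2H},\qquad \|q'\alpha\|\le e^{C_2H}b^{-\Lambda H},
$$
with $C_2$ independent of $\Lambda$. This is impossible if $\Lambda$ is large enough. Hence $\|qb^rY_\ell\|>b^{-2k^i}\ge b^{-C_1H}$.
\end{proof}

\subsection{Non-concentration of the limit measures}

From now on we assume {\bf (A1-3)}.

\begin{lem}\label{span}
There is $B_1\ge2$ such that the following hold for all $n\ge1$.
\begin{enumerate}
\item Let $x\in\T^d$. If $\P(ug_nx\in J)>C_0e^{-c_0n}$ for some arc $J\subset\T$ of length $\delta$, then $\|qx\|\le B_1^n\delta$ for some integer $1\le q\le B_1^n$.
\item If $y\in\R^d$ and $|y|>2B_1^n$, then $\P(|ug_ny-t|\le1)\le C_0e^{-c_0n}$ for all $t\in\R$.
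\end{enumerate}
\end{lem}

\begin{proof}
By {\bf (A1)}, the values of $ug_n$ on an event of probability greater than $C_0e^{-c_0n}$ do not lie in an affine hyperplane. So $d$ differences of such values form the rows of a nonsingular integer matrix $N$. For a suitable $B_1$, both $|\det N|$ and $\sqrt d\,|\adj N|$ are at most $B_1^n$.

In case (1) we have $\|Nx\|\le\sqrt d\,\delta$, and we take $q=|\det N|$. If (2) failed, we would have $|Ny|\le2\sqrt d$, hence $|y|\le2B_1^n$.
\end{proof}

\begin{lem}\label{repel}
Let $0<\epsilon\le\min(1,c_0/2)$, $0<\delta<1$ and $n\ge1$. Suppose that $x\in\T^d$ satisfies $\|qx\|\ge e^{-c_0n/2}$ for all integers $1\le q\le e^{\epsilon n}$. Then
$$
\P(\|g_nx\|\le\delta)\le C\delta^c+Cne^{-c_0\epsilon n}.
$$
\end{lem}

\begin{proof}
Let $\Delta=\max_i|\det A_i|$ and $K=B\Delta^2$. For $i\ge1$, an \emph{approximation of depth $i$} of a point $x'\in\T^d$ is a pair $(z,y)\in\T^d\times\R^d$ such that $x'=z+y$, the point $z$ has order $q\le\Delta^i$, and $q^2|y|\le K$.

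A given point has at most $Ci$ approximations of depth $i$. Indeed, distinct rational vectors with denominators in $[2^a,2^{a+1})$ are at least $4^{-a-1}$ apart, so a ball of radius $K4^{-a}$ contains at most $C$ of them.

For $0\le i\le n$, set $x_i=G_{i+1}\cdots G_nx$. Then $g_nx=g_ix_i$, and $g_i$ is independent of $x_i$. Suppose that $g_nx$ is represented by $y_0\in\R^d$ with $|y_0|\le\delta$. Put $y_i=g_i^{-1}y_0$ and $z_i=x_i-y_i$. Then $z_0=0$ and $G_{i+1}z_{i+1}=z_i$, so the order $q_i$ of $z_i$ satisfies $q_{i+1}\le\Delta q_i$. The numbers $\theta_i=q_i^2|y_i|$ thus satisfy $\theta_0\le\delta$ and $\theta_{i+1}\le K\theta_i$.

Let $i$ be the first index with $\theta_i\ge1$, or $i=n$ if there is none. Then $(z,y)=(z_i,y_i)$ is an approximation of depth $i$ of $x_i$, and
\begin{equation}\label{land}
g_iz=0,\qquad |g_iy|\le1 .
\end{equation}
For each $i$ we condition on $x_i$, and bound the probability of \eqref{land} for each of its approximations $(z,y)$ that can arise in this way. Let $q$ be the order of $z$.

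In the first case, $q^2|y|\ge1$ and $i\ge\log(1/\delta)/\log K$. Either $q\ge e^{c_0i/2}$ or $|y|\ge e^{-c_0i}$. By {\bf (A3)} or {\bf (A2)} respectively, \eqref{land} has probability at most $C_0e^{-ci}$. The total contribution of this case is at most
$$
\sum_{i\ge\log(1/\delta)/\log K}Cie^{-ci}\le C\delta^{c'}
$$
for some constant $c'>0$.

In the second case, $i=n$ and $x_n=x$. Either $q>e^{\epsilon n}$ or $|y|\ge\|qx\|/q\ge e^{-c_0n}$. By {\bf (A3)} or {\bf (A2)} again, \eqref{land} has probability at most $C_0e^{-c_0\epsilon n}$. There are at most $Cn$ approximations to consider.
\end{proof}

From any sequence of integers tending to infinity, we can extract a subsequence $(L_i)$ such that $\nu_{L_i-n}$ converges weakly to a measure $\nu^{(n)}$ for every $n\ge0$. Fix such a subsequence. Each $\nu^{(n)}$ is invariant under $x\mapsto bx$. By \eqref{walk},
\begin{equation}\label{stat}
\nu^{(n)}=\frac1k\sum_{i=0}^{k-1}(A_i)_*\nu^{(n+1)}\qquad(n\ge0).
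\end{equation}

\begin{prop}\label{frost}
There is $\kappa>0$ such that $\nu^{(0)}\{x:ux\in J\}\le C\delta^\kappa$ for every arc $J$ of length $\delta$.
\end{prop}

\begin{proof}
We first show that every weak limit point $\nu$ of $(\nu_L)$ satisfies
\begin{equation}\label{nearq}
\nu\{x:\|qx\|<\delta\}\le C\delta^c\qquad(q\ge1,\ \delta>0).
\end{equation}
Fix $q$ and $\delta<1/2$. Let $\ell=\lfloor\sqrt L\rfloor$ and $n=L-\ell$. As $L\to\infty$, the proportion of $r<k^\ell$ with $r\le k^\ell-L^2$ tends to 1. For these $r$, the right-hand side of \eqref{walk} tends to 0 uniformly.

Choose $\epsilon$ as in Lemma~\ref{repel}, with $\epsilon C_1\log b\le c_0/4$. By Lemma~\ref{dioph}, for large $L$ the points $qb^rY_\ell$ with $r\le k^\ell-L^2$ satisfy the hypothesis of Lemma~\ref{repel}. Hence
$$
\limsup_{L\to\infty}\nu_L\{x:\|qx\|<\delta\}\le C(2\delta)^c .
$$
Since the set is open, \eqref{nearq} follows.

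Now \eqref{stat}, Lemma~\ref{span}(1) and \eqref{nearq} applied to $\nu^{(n)}$ give, for every $n\ge1$,
$$
\nu^{(0)}\{x:ux\in J\}\le C_0e^{-c_0n}+CB_1^n(2B_1^n\delta)^c .
$$
We conclude by taking $n=\lceil\epsilon'\log(1/\delta)\rceil$, with $\epsilon'>0$ a small constant.
\end{proof}

\subsection{Fourier transforms of conditional measures}

The following statement does not involve the matrices.

\begin{prop}\label{flat}
Let $(\Omega,\P,T)$ be an invertible ergodic system on a standard Borel space. Let $X:\Omega\to[0,1)^d$ be measurable and satisfy $X\circ T=bX-D$, where $D=\lfloor bX\rfloor$ coordinatewise. Let $\F$ be a $\sigma$-algebra such that $T^{-1}\F=\F\vee\sigma(D)$ and $D$ is not $\F$-measurable. Set
$$
\Psi(\zeta)=\E\,\big|\E(e(\zeta X)\mid\F)\big|^2 .
$$
There is a unit vector $y\in\R^d$ with the following property. Let $\rho>0$ and $R_n\to\infty$. Let $w_n$ be probability measures on $\{|\zeta|\le R_n\}$ such that, for large $n$,
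$$
\sup_{t\in\R}w_n\{\zeta:|\zeta y-t|\le1\}\le R_n^{-\rho}.
$$
Then $\int\Psi\,{\rm d}w_n\to0$.
\end{prop}

\begin{proof}
Let $\eta$ be the conditional law of $X$ given $\F$, and let $\Gamma$ be its covariance matrix. Let $V$ be the range of $\Sigma=\E\Gamma$, and let $p=\dim V$. Almost surely, $\eta$ is carried by a translate of $V$. Since $X$ is not $\F$-measurable, $p\ge1$. We take for $y$ any unit vector of $V$. Identifying rows with columns, we see that $\varphi(\zeta)=|\widehat\eta(\zeta)|^2$ depends only on the orthogonal projection of $\zeta$ on $V$.

Let $\F_j=T^{-j}\F$. We have $X=X^{(j)}+b^{-j}X\circ T^j$, where the truncation $X^{(j)}=b^{-j}\lfloor b^jX\rfloor$ is $\F_j$-measurable. Given $\F_j$, the law of $X\circ T^j$ is $\eta\circ T^j$. By Jensen's inequality,
\begin{equation}\label{zoom}
\varphi(\zeta)\le\E\big(\varphi(b^{-j}\zeta)\circ T^j\mid\F\big)\qquad(j\ge0).
\end{equation}
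Also, since $|\sin\pi t|\ge2|t|$ for $|t|\le1/2$,
\begin{equation}\label{small}
1-\varphi(\zeta)=\iint2\sin^2\big(\pi\zeta(x-x')\big)\,{\rm d}\eta(x)\,{\rm d}\eta(x')\ge16\,\zeta\Gamma\zeta^{\top}\quad\text{if }|\zeta|\le\frac1{2\sqrt d}.
\end{equation}

Fix an integer $N>\max(11,11d/\rho)$. We shall prove that $\limsup_n\int\Psi\,{\rm d}w_n\le2/N$, which suffices. Let $\ell$ be an integer, large in terms of $N$ and of the system, and set $m=N\ell$ and $r=b^{8\ell}$.

\medskip\noindent
\emph{Step 1: a gap for one measure.} Let $\Omega_0\in\F$ be the event that, as quadratic forms on $V$,
$$
\E\Big(\frac1\ell\sum_{a\ell\le j<(a+1)\ell}\Gamma\circ T^j\ \Big|\ \F\Big)\ge\frac\Sigma2\qquad\text{for }2\le a\le N+1 .
$$
By the $L^1$ ergodic theorem, $\P(\Omega_0)\ge1-N^{-2}$ for large $\ell$.

Let $\zeta\in V$ with $1\le|\zeta|\le b^m$, and choose $a\in\{2,\dots,N+1\}$ with $b^{(a-2)\ell}\le|\zeta|\le b^{(a-1)\ell}$. Apply \eqref{zoom} and \eqref{small} for each $j\in[a\ell,(a+1)\ell)$ and average. On $\Omega_0$ we get $1-\varphi(\zeta)\ge8b^{-2(a+1)\ell}\zeta\Sigma\zeta^\top$. As $\Sigma$ is positive definite on $V$, for large $\ell$ we have almost surely on $\Omega_0$
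\begin{equation}\label{gap}
|\widehat\eta(\zeta)|^2\le1-b^{-7\ell}\qquad(\zeta\in V,\ 1\le|\zeta|\le b^m).
\end{equation}

\medskip\noindent
\emph{Step 2: convolutions at one scale.} Consider $r$ probability measures carried by translates of $V$, at least half of which satisfy \eqref{gap}. By \eqref{esseen} applied in $V$, their convolution gives to any ball of radius $b^{-m}$ a mass at most
$$
C_db^{-mp}\big(1+b^{mp}\exp(-b^\ell/4)\big)\le2C_db^{-mp}.
$$
Here and below $C_d$ depends only on $d$. So, for large $\ell$, it gives to any ball of radius $3r\sqrt d\,b^{-m}$ a mass at most
$$
Q=b^{-(N-9)\ell p}.
$$
From now on $\ell$ is fixed.

\medskip\noindent
\emph{Step 3: iteration over the scales.} For $J\ge1$, let $\Omega_1$ be the set of $\omega$ such that $T^{jm}\omega\notin\Omega_0$ for at most $J/N$ values of $j\in[0,J)$. By Markov's inequality, $\P(\Omega_1^c)\le1/N$.

Take independent points $\omega_1,\dots,\omega_r$ of law $\P$, and set
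$$
S=\sum_{i=1}^rX(\omega_i),\qquad S_j=\sum_{i=1}^rX^{(jm)}(\omega_i),\qquad\mathcal G_j=\F_{jm}^{\otimes r}.
$$
Then $S_j$ is $\mathcal G_j$-measurable and $|S-S_j|\le r\sqrt d\,b^{-jm}$. Fix $t\in\R^d$. Consider the events
\begin{align*}
E_j&=\{|S_{j+1}-t|\le2r\sqrt d\,b^{-(j+1)m}\}\in\mathcal G_{j+1},\\
F_j&=\{T^{jm}\omega_i\in\Omega_0\text{ for at least $r/2$ indices }i\}\in\mathcal G_j .
\end{align*}
Given $\mathcal G_j$, the law of $b^{jm}(S-S_j)$ is the convolution of the measures $\eta(T^{jm}\omega_i)$. On $E_j$ we have $|S-t|\le3r\sqrt d\,b^{-(j+1)m}$. So Step 2 gives $\P(E_j\mid\mathcal G_j)\le Q$ on $F_j$. Conditioning successively, we get
$$
\E\Big(\prod_{0\le j<J}\mathbf 1_{E_j}Q^{-\mathbf 1_{F_j}}\ \Big|\ \mathcal G_0\Big)\le1 .
$$
If $|S-t|\le b^{-Jm}$, then all the $E_j$ with $j<J$ occur. If all the $\omega_i$ lie in $\Omega_1$, then $F_j$ fails for at most $2J/N$ values of $j<J$. Therefore
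\begin{equation}\label{ball}
\P\big(|S-t|\le b^{-Jm},\ \omega_1,\dots,\omega_r\in\Omega_1\mid\mathcal G_0\big)\le Q^{(1-2/N)J}\le b^{-(1-11/N)Jmp}.
\end{equation}

\medskip\noindent
\emph{Step 4: conclusion.} Let $\eta_1=\P(\{X\in\cdot\}\cap\Omega_1\mid\F)$, and let $\lambda$ be the expectation of the convolution of $\eta_1$ with its reflection. This is a measure of mass at most 1, carried by the ball of radius $\sqrt d$ in $V$. It satisfies
$$
\widehat\lambda=\E|\widehat{\eta_1}|^2\ge0,\qquad\Psi\le\widehat\lambda+2\P(\Omega_1^c)\le\widehat\lambda+2/N .
$$
By \eqref{ball}, $\mathsf m(\lambda^{*r},b^{-Jm})\le b^{-(1-11/N)Jmp}$.

For large $n$, choose $J$ with $R_n\le b^{Jm}\le b^mR_n$. Let $w$ be the projection of $w_n$ on $V$. Since $y\in V$, we have $\mathsf m(w,1)\le R_n^{-\rho}$. Apply Jensen's inequality, and then \eqref{sieve} in $V$ with $\rho_1=r\sqrt d$ and $\rho_2=b^{Jm}$:
$$
\Big(\int\widehat\lambda\,{\rm d}w\Big)^{2r}\le\Big(\int\widehat{\lambda^{*r}}\,{\rm d}w\Big)^2\le C_d\,r^pb^{11Jmp/N}R_n^{-\rho}=O\big(R_n^{11d/N-\rho}\big).
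$$
This tends to 0, and $r$ is fixed. Hence $\limsup_n\int\Psi\,{\rm d}w_n\le2/N$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We show that $\widehat{\nu^{(0)}}(hu)=0$ for every integer $h\ne0$.

By \eqref{stat} and Kolmogorov's theorem, there is a law $\P_0$ on the sequences $((G_n)_{n\ge1},(x_n)_{n\ge0})$ with the following properties. We have $x_{n-1}=G_nx_n$, the point $x_n\in\T^d$ has law $\nu^{(n)}$, and $G_1,\dots,G_n$ are i.i.d. as before and independent of $x_n$. The map $T$ which fixes every $G_n$ and multiplies every $x_n$ by $b$ preserves $\P_0$. Passing to the natural extension, we may assume that $T$ is invertible. Let $X\in[0,1)^d$ represent $x_0$, and let $D=\lfloor bX\rfloor$.

By Proposition~\ref{frost}, $\nu^{(0)}$ gives mass at most $Cb^{-\kappa j}$ to each $b$-adic cube of side $b^{-j}$. Conditioning on an invariant set of positive probability only changes the constant $C$. So, on any such set, the digit process $(D\circ T^j)_j$ has entropy at least $\kappa\log b$. Consequently, this process has positive entropy under almost every ergodic component of $\P_0$.

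Fix such a component $\P$, and call this entropy $h_0>0$. Under $\P$ the matrices $G_n$ are constant, since they are $T$-invariant. Define
$$
z_n=x_n-g_n^{-1}X\in\T^d .
$$
Since $g_nz_n=0$, the variable $z_n$ takes finitely many values. Moreover,
\begin{equation}\label{zn}
z_{n-1}=G_nz_n,\qquad z_n\circ T=bz_n+g_n^{-1}D .
\end{equation}
Let $\F^{(n)}$ be the past of the finite-valued stationary process generated by $(D,z_n\circ T)$, that is,
$$
\F^{(n)}=\sigma\big(D\circ T^{-j},\ z_n\circ T^{1-j}:\ j\ge1\big).
$$
By \eqref{zn}, these $\sigma$-algebras increase with $n$, and $T^{-1}\F^{(n)}=\F^{(n)}\vee\sigma(D)$. So the entropy of that process is $H(D\mid\F^{(n)})$. It is at least $h_0$, because the digit process is a factor. Hence $\F=\bigvee_n\F^{(n)}$ satisfies $T^{-1}\F=\F\vee\sigma(D)$ and $H(D\mid\F)\ge h_0$. Proposition~\ref{flat} therefore applies, and provides $\Psi$ and $y$.

Let $\xi\in\Z^d$ be a row and let $j\ge0$. Since $\P$ is invariant and $z_n$ is $\F$-measurable,
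\begin{equation}\label{key}
|\E e(\xi x_n)|^2=\big|\E\big(e(b^j\xi z_n)\,e(b^j\xi g_n^{-1}X)\big)\big|^2\le\Psi(b^j\xi g_n^{-1}).
\end{equation}
Let $j_n$ be the least integer with $b^{j_n}>2(BB_1)^n$. Let $w_n$ be the law of the row
$$
hb^{j_n}uM_n(m)g_n^{-1},\qquad m\text{ uniform in }[0,k^n).
$$
It is carried by a ball of center 0 and radius $R_n=e^{C_hn}$, for some constant $C_h$. As $|hb^{j_n}g_n^{-1}y|>2B_1^n$, Lemma~\ref{span}(2) gives $w_n\{|\zeta y-t|\le1\}\le C_0e^{-c_0n}$ for all $t$. By Proposition~\ref{flat} and \eqref{key},
$$
\lim_{n\to\infty}k^{-n}\sum_{m<k^n}\big|\E e(huM_n(m)x_n)\big|=0 .
$$
This holds for almost every ergodic component. On the other hand, \eqref{stat} gives, for every $n$,
$$
\widehat{\nu^{(0)}}(hu)=k^{-n}\sum_{m<k^n}\int e(huM_n(m)x_n)\,{\rm d}\P_0 .
$$
By dominated convergence, $\widehat{\nu^{(0)}}(hu)=0$.

Since the initial sequence of integers was arbitrary, the image of $\nu_L$ under $u$ converges to Lebesgue measure. By \eqref{tail}, so does the empirical measure of $(b^j\alpha)_{j<k^L}$. If $k^{L-1}<N\le k^L$, the empirical measure of $(b^j\alpha)_{j<N}$ is at most $k$ times the latter. Each of its limit points as $N\to\infty$ is thus absolutely continuous and invariant under multiplication by $b$. By ergodicity it is Lebesgue measure, and $\alpha$ is normal in base $b$. \qed

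\section{Proofs of Theorems~\ref{criterion} and~\ref{speed}}\label{Proofs2}

\subsection{Proof of Theorem~\ref{criterion}}

\emph{Proof of {\bf (A1)}.} We derive a spectral gap from the absence of invariant measures on Grassmannians, by an argument in the tradition of Furstenberg and Shalom \cite{Sh}.

Let $\mathcal W$ be the set of nonempty affine subspaces of the row space which are not sums of blocks; the empty sum $\{0\}$ counts as a sum of blocks. Invertible block diagonal matrices act on $\mathcal W$ by $g\cdot W=Wg^{-1}$.

We first attach to each $W\in\mathcal W$ a nonzero proper linear subspace of one block. Project along the sum of the blocks contained in the direction of $W$. This gives an affine subspace $W'\ne\{0\}$ of the sum of the other blocks, whose direction $W_0$ contains no block.

If $W_0=\{0\}$, then $W'$ is a nonzero vector, and we take the line spanned by its first nonzero block component. Otherwise, order the sets of blocks in a fixed way compatible with inclusion, and consider the first set whose sum meets $W_0$ in a nonzero subspace $W_1$. By minimality, $W_1$ projects injectively to each block of this set. These projections cannot all be onto: since the orders are distinct, the set would consist of a single block, contained in $W_0$. We take the image of the first projection which is not onto.

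Passing to annihilators, we obtain an equivariant map from $\mathcal W$ to a compact space $\mathcal K$, namely the disjoint union of the Grassmannians of nonzero proper subspaces of the column blocks.

Let $\Pi$ be the average of the unitary operators by which $A_0,\dots,A_{k-1}$ act on $\ell^2(\mathcal W)$. We claim that $\Pi^\ell$ has norm less than 1 for some $\ell$. Suppose not. For each $\ell$ there are then unit vectors $\phi_i$ such that $g\cdot\phi_i-g'\cdot\phi_i\to0$ for all products $g,g'$ of length $\ell$. Push the probability measures $|\phi_i|^2$ to $\mathcal K$ and take a weak limit. This gives a probability measure $\vartheta_\ell$ such that $g\vartheta_\ell=g'\vartheta_\ell$ for all products of length $\ell$. Canceling a common left factor, the same holds for each smaller length.

Let $\ell\to\infty$ along a subsequence, restrict the limit to a Grassmannian of positive mass, and normalize. We obtain a probability measure $\vartheta$ on one Grassmannian such that $\vartheta_n'=g_n\vartheta$ is not random, for every $n$. Let $Z$ be the random line given by Theorem~\ref{RM}(1) for the corresponding block, and let $\dist(Z,U)$ be the sine of the angle between $Z$ and $U$. The function $\psi(U)=\E\dist(Z,U)$ is continuous and positive on the Grassmannian. Hence
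$$
0<\min\psi\le\int\psi\,{\rm d}\vartheta_n'=\E\int\dist(Z,g_nU)\,{\rm d}\vartheta(U).
$$
The right-hand side tends to 0 by Theorem~\ref{RM}(1) and dominated convergence. This contradiction proves the claim.

If $g_n'$ and $g_n''$ are independent copies of $g_n$, it follows that
$$
\P(g_n'\cdot W=g_n''\cdot W)=\|\Pi^n\delta_W\|_{\ell^2}^2\le Ce^{-cn}\qquad(W\in\mathcal W).
$$
For $0\le a<d$, let $p_a(n)$ be the supremum of $\P(ug_n\in W)$ over the affine subspaces $W$ of dimension at most $a$, and let $p_{-1}=0$. Conditioning on the last factor shows that $p_a$ is nonincreasing. Proper sums of blocks have probability zero, since every block component of $ug_n$ is nonzero. For $W\in\mathcal W$ of dimension at most $a$, the Cauchy--Schwarz inequality gives
$$
\P(ug_ng_n'\in W)^2\le\P\big(ug_n\in(g_n'\cdot W)\cap(g_n''\cdot W)\big)\le Ce^{-cn}+p_{a-1}(n).
$$
Thus $p_a(2n)^2\le Ce^{-cn}+p_{a-1}(n)$. By induction on $a$, $p_{d-1}$ decays exponentially, which is {\bf (A1)}.

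\medskip\noindent
\emph{Proof of {\bf (A2)}.} By considering the largest block component of $y$, we may assume that there is only one block. As $|\det A_i|\ge1$, Theorem~\ref{RM}(2) provides $n_0$ such that $\E\log|g_{n_0}y|\ge1$ for all unit vectors $y$. These logarithms are uniformly bounded. So, for a small $\gamma>0$,
$$
\E|g_{n_0}y|^{-\gamma}\le(1-\gamma/2)|y|^{-\gamma}\qquad(y\ne0).
$$
Iteration and Markov's inequality give {\bf (A2)}.

\medskip\noindent
\emph{Proof of {\bf (A3)}.} Fix a prime $p$ and a block, of order $d'$. Let $\val$ denote the least $p$-adic valuation of the entries of a vector. The real algebra spanned by the products acts irreducibly and contains a matrix of rank one, so it is the full matrix algebra. We can thus choose products $h_1,\dots,h_{d'^2}$ and an integer $a\geq1$ such that each matrix unit is a rational combination of the $h_i$ with coefficients of valuation at least $-a$.

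Let $y\ne0$ be an integer vector and let $g$ be a product. Since $g$ has an entry prime to $p$, some matrix unit $E$ satisfies $\val(gEy)=\val y$. Hence $\val(gh_iy)\le\val y+a$ for some $i$. For every $n$, there is therefore an index $i$ such that
$$
\P\big(\val(g_nh_iy)\le\val y+a\big)\ge d'^{-2}.
$$
Consider the Markov chain $y_n=G_n\cdots G_1y$, along which $\val$ is nondecreasing. Its first steps multiply to $h_i$ with probability bounded below. So there is $\theta>0$, independent of $y$, such that
$$
\P\Big(\sup_n\val y_n\le\val y+a\Big)\ge\theta .
$$
One step increases $\val$ by at most $a'$, the largest valuation of the determinants. By the strong Markov property,
$$
\P\Big(\sup_n\val y_n>\val y+t(a+a')\Big)\le(1-\theta)^t\qquad(t=1,2,\dots).
$$
Since $y_n$ has the law of $g_ny$, we get $\P(\val(g_ny)\ge j)\le Ce^{-cj}$ whenever $\val y=0$, uniformly in $n$.

Now let $z$ have order $q>1$, with $\P(g_nz=0)>0$. Every prime factor of $q$ divides $\prod_i\det A_i$. There are finitely many such primes, so some $p^j$ exactly dividing $q$ satisfies $p^j\ge q^{c}$. In some block, $(q/p^j)z$ is represented by $y/p^j$ with $y$ integral and $\val y=0$. If $g_nz=0$, then $\val(g_ny)\ge j$ in this block. This gives {\bf (A3)}. \qed

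\subsection{Proof of Theorem~\ref{speed}}

We first show that there is $c_1>0$ such that, for large $L$,
\begin{equation}\label{decay}
|\widehat{\nu_L}(a)|\le e^{-c_1L}\qquad(a\in\Z^d,\ 0<|a|\le e^{c_1L}).
\end{equation}
Let $\epsilon>0$ be small. Set $\ell=\lfloor\epsilon L\rfloor$, $n=L-\ell$ and $t=e^{-\epsilon L}$. Let $0<|a|\le e^{\epsilon L}$, and let $x=b^rY_\ell$ with $0\le r\le k^\ell-L^2$.

If $|\E e(ag_nx)|>2t$, Theorem~\ref{RM}(3) gives an integer $1\le q\le e^{3K\epsilon L}$ with $\|qx\|\le qe^{-\lambda n}$. But Lemma~\ref{dioph} gives $\|qx\|\ge b^{-C_1(1+3K)\epsilon L}$. These bounds are incompatible for small $\epsilon$ and large $L$. So $|\E e(ag_nx)|\le2t$. Averaging over $r$ and using \eqref{walk}, we obtain
$$
|\widehat{\nu_L}(a)|\le2e^{-\epsilon L}+L^2k^{-\ell}+C|a|B^Lb^{-L^2},
$$
which proves \eqref{decay}.

Now let $N$ be large, with $k^{L-1}<N\le k^L$. For a new small $\epsilon>0$, set $n=\lfloor\epsilon L\rfloor$ and $\ell=L-n$. Let $1\le|h|\le e^{\epsilon L}$. Write $j=k^\ell m+r$ with $0\le r<k^\ell$, and put $\xi_m=uM_n(m)$.

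By \eqref{walk} and \eqref{tail}, $\|b^j\alpha-\xi_mb^rY_\ell\|\le CB^Lb^{-L^2}$ whenever $r\le k^\ell-L^2$. Discarding the last incomplete block, we find that $\sum_{j<N}e(hb^j\alpha+j\theta)$ differs by $O(k^\ell+k^nL^2)$ from
$$
S=\sum_{0\le r<k^\ell}e(r\theta)\sum_{0\le m<\lfloor N/k^\ell\rfloor}e(k^\ell m\theta)\,e(h\xi_mb^rY_\ell).
$$
By the Cauchy--Schwarz inequality in $r$,
$$
|S|^2\le k^{2\ell}\sum_{0\le m,m'<k^n}\big|\widehat{\nu_\ell}\big(h(\xi_m-\xi_{m'})\big)\big| .
$$
Since $\alpha$ is irrational, $u\ne0$, so Theorem~\ref{criterion} gives {\bf (A1)}. Hence the pairs with $\xi_m=\xi_{m'}$ form a proportion at most $C_0e^{-c_0n}$. For the other pairs, $|h(\xi_m-\xi_{m'})|\le2|u|B^ne^{\epsilon L}\le e^{c_1\ell}$ if $\epsilon$ is small, and \eqref{decay} applies. Therefore
$$
|S|^2\le k^{2L}\big(C_0e^{-c_0n}+e^{-c_1\ell}\big),
$$
and the theorem follows. \qed

\begin{thebibliography}{99}

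\bibitem{AS} J.-P. Allouche, J. Shallit, The ring of $k$-regular sequences, \emph{Theoret. Comput. Sci.} 98 (1992), 163--197.

\bibitem{BC} D. H. Bailey, R. E. Crandall, On the random character of fundamental constant expansions, \emph{Experiment. Math.} 10 (2001), 175--190.

\bibitem{BaL} J. Barral, P. Loiseau, Large deviations for the local fluctuations of random walks and new insights into the ``randomness'' of Pi, arXiv:1004.3713.

\bibitem{BBC} J. P. Bell, Y. Bugeaud, M. Coons, Diophantine approximation of Mahler numbers, \emph{Proc. London Math. Soc.} 110 (2015), 1157--1206; arXiv:1307.4123.

\bibitem{BQ1} Y. Benoist, J.-F. Quint, Mesures stationnaires et ferm\'es invariants des espaces homog\`enes, \emph{Ann. of Math.} 174 (2011), 1111--1162.

\bibitem{BQ2} Y. Benoist, J.-F. Quint, \emph{Random Walks on Reductive Groups}, Springer, 2016.

\bibitem{BD} V. Bergelson, T. Downarowicz, On preservation of normality and determinism under arithmetic operations, arXiv:2506.12929.

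\bibitem{BI} E. Bombieri, H. Iwaniec, On the order of $\zeta(\frac12+it)$, \emph{Ann. Scuola Norm. Sup. Pisa} 13 (1986), 449--472.

\bibitem{BoL} P. Bougerol, J. Lacroix, \emph{Products of Random Matrices with Applications to Schr\"odinger Operators}, Birkh\"auser, 1985.

\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus, \emph{J. Amer. Math. Soc.} 24 (2011), 231--280.

\bibitem{Bu} Y. Bugeaud, \emph{Distribution Modulo One and Diophantine Approximation}, Cambridge University Press, 2012.

\bibitem{Co} M. Coons, The transcendence of series related to Stern's diatomic sequence, \emph{Int. J. Number Theory} 6 (2010), 211--217.

\bibitem{DGW} Y. Dayan, A. Ganguly, B. Weiss, Random walks on tori and normal numbers in self similar sets, arXiv:2002.00455.

\bibitem{DMR} M. Drmota, C. Mauduit, J. Rivat, Normality along squares, \emph{J. Eur. Math. Soc.} 21 (2019), 507--548.

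\bibitem{GM} I. Ya. Goldsheid, G. A. Margulis, Lyapunov indices of a product of random matrices, \emph{Russian Math. Surveys} 44 (1989), no.~5, 11--71.

\bibitem{HdS} W. He, N. de Saxc\'e, Linear random walks on the torus, arXiv:1910.13421; Semisimple random walks on the torus, arXiv:2204.11453.

\bibitem{HS} M. Hochman, P. Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} 175 (2012), 1001--1059.

\bibitem{Ho} B. Host, Nombres normaux, entropie, translations, \emph{Israel J. Math.} 91 (1995), 419--428.

\bibitem{Kh} O. Khalil, Exponential mixing via additive combinatorics, arXiv:2305.00527.

\bibitem{LMP} E. Lindenstrauss, D. Meiri, Y. Peres, Entropy of convolutions on the circle, \emph{Ann. of Math.} 149 (1999), 871--904.

\bibitem{Mah} K. Mahler, Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen, \emph{Math. Ann.} 101 (1929), 342--366.

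\bibitem{Man} C. Manai, Digit mixing under polynomial maps, arXiv:2606.08325.

\bibitem{Ra} G. Rauzy, Nombres normaux et processus d\'eterministes, \emph{Acta Arith.} 29 (1976), 211--225.

\bibitem{Sh} Y. Shalom, Explicit Kazhdan constants for representations of semisimple and arithmetic groups, \emph{Ann. Inst. Fourier} 50 (2000), 833--863.

\bibitem{TV} T. Tao, V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{Wa} D. D. Wall, \emph{Normal Numbers}, Ph.D. thesis, University of California, Berkeley, 1949.

\end{thebibliography}

\end{document}
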